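\documentclass{llncs}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{algorithm}
\usepackage{algpseudocode}

\newcommand{\Endproof}{\hfill$\Box$}
\newcommand{\dyck}{\textnormal{\textsc{Dyck}}}
\newcommand{\Type}{\mathit{Type}}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\rg}{rg}
\DeclareMathOperator{\pre}{pre}
\DeclareMathOperator{\suf}{suf}
\DeclareMathOperator{\ext}{ext}

\begin{document}

\title{Quantum Algorithm for Dyck and Star-Free Languages without Logarithmic Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We study the recognition of well-balanced strings of length $n$ with $t$ types of brackets and nesting depth at most $k$. We give a quantum algorithm with query complexity $O(41^k\sqrt n)$, where the hidden constant does not depend on $k$, $n$ or $t$. The previous bound was $O(\sqrt n(\log n)^{0.5k})$, even for one type of brackets. Together with the known lower bound, our result shows that the complexity is $2^{\Theta(k)}\sqrt n$ for $k\le\log_2 n$, and $\Theta(\sqrt n)$ for every fixed depth.

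The same algorithm recognizes every star-free regular language with $O(\sqrt n)$ queries. This removes the polylogarithmic factor from the theorem of Aaronson, Grier and Schaeffer.
\end{abstract}

\section{Introduction}

Quantum algorithms decide many properties of a string with far fewer queries than classical ones. Grover's search \cite{g96} is the basic example, and formal languages are a natural setting in which to ask how far its speed-up extends.

Aaronson, Grier and Schaeffer \cite{ags2019} divided the regular languages into three classes, with \emph{quantum query complexity} $\Theta(1)$, $\tilde\Theta(\sqrt n)$ and $\Theta(n)$. The core of their theorem is an algorithm for the \emph{star-free} languages. It makes $\sqrt n(\log n)^{O(1)}$ queries, with an exponent that depends on the language. Lee and Santha \cite{ls2026} recently reduced this exponent to $O((N\log N)^{1/3})$, where $N$ is the size of the syntactic monoid. For the simple language $\Sigma^*20^*2\Sigma^*$ over $\Sigma=\{0,1,2\}$, Childs et al.\ \cite{ckksw2022} obtained $O(\sqrt{n\log n})$.

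A much studied family of star-free languages is that of the Dyck languages of bounded depth. The problem $\dyck_{k,n,t}$ asks whether a string of $n$ brackets of $t$ types is well-balanced and has nesting depth at most $k$. For $t=1$, Ambainis et al.\ \cite{abi2020} gave an algorithm with $O(\sqrt n(\log n)^{0.5k})$ queries. They also proved the lower bound $\Omega(c^k\sqrt n)$ for a constant $c>1$ and all $k\le\log_2 n$; see Buhrman et al.\ \cite{bps2019} for related lower bounds. Khadiev and Kravchenko \cite{kk2021} extended the upper bound to arbitrary $t$. Cornelissen \cite{c2025} noted that $O(\sqrt n)$ queries suffice for $t=1$ and $k\le2$, and gave an algorithm with $O(\sqrt{n\log n})$ queries for $k=3$. Whether the logarithm in the general bound can be replaced by a constant is stated as an open problem in \cite[Section~9.3.4]{k2022}.

We show that it can. For all $k$, $n$ and $t$,
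\[
Q(\dyck_{k,n,t})=O(41^k\sqrt n).
\]
This is optimal for every fixed $k$. For $k\le\log_2 n$ it matches the lower bound up to the base of the exponential. The earlier bound becomes trivial at depth $\Theta(\log n/\log\log n)$, while the new one is still $O(n^{0.99})$ at depth $\frac1{11}\log_2 n$. The proof uses only four properties of bracket strings, and these hold in every finite aperiodic monoid. As a result, every star-free language has query complexity $O(\sqrt n)$.

Like the algorithms of \cite{ags2019,abi2020,kk2021}, ours works in stages, and each stage looks for a forbidden substring with the help of the previous stage. Those algorithms try $\log n$ scales for the unknown length of the substring, and pay for this at every stage. We instead cut the input into the maximal dyadic blocks that the previous stage can handle. A forbidden substring is visible near one of these blocks, at a cost proportional to the square root of the length of the block. If the partition were known, searching it would therefore cost $O(\sqrt n)$. It is not known, and search with unknown costs has a nonconstant overhead in general \cite{akv2023}. Our main new tool, Lemma~\ref{lm:leaf}, searches the partition with constant overhead. It descends the dyadic tree and, at each node, measures only the block around one random position.

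To keep the constant factors under control, we compose solutions of the dual adversary program and convert to a quantum algorithm once, at the end. This follows the approach to divide and conquer of Childs et al.\ \cite{ckksw2022}. Building such solutions from randomized decision trees is due to Beigi and Taghavi \cite{bt2020}. Lee and Santha \cite{ls2026} extended that method to subroutine calls, and refined it to obtain bounds without logarithms for commutative monoids. Input-dependent costs of such solutions were studied by Belovs and Yolcu \cite{by2023}.

Section~\ref{sec:prelims} gives the definitions and the composition rules. Section~\ref{sec:algo} presents the algorithm, with the upper and lower bounds in Section~\ref{sec:compl}. Section~\ref{sec:general} treats arbitrary encodings of brackets and star-free languages.

\section{Preliminaries}\label{sec:prelims}

\subsection{Definitions}

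We write $[l,r]=\{l,\dots,r\}$ and call such a set of positions a \emph{window}. The substring of $w$ in a window $W=[l,r]$ is $w[W]=w[l,r]$. It is the empty string $\varepsilon$ if $r<l$.

As in \cite{kk2021}, brackets are the symbols of $\Sigma=\{1,\dots,2t\}$. Odd symbols are opening, even symbols are closing, and $\Type(a)=\lceil a/2\rceil$. The \emph{heights} of a string $w$ of length $m$ are $H_0,\dots,H_m$, where $H_i$ is the number of opening brackets minus the number of closing brackets in $w[1,i]$. The \emph{range} of $w$ is
\[
\rg(w)=\max_i H_i-\min_i H_i .
\]
Positions $l<r$ are \emph{partners} if $H_{l-1}=H_r<H_i$ for all $l\le i<r$. This is the usual matching of brackets with their types ignored, and it depends only on $w[l,r]$. A closing bracket at position $r$ has no partner iff $H_r<H_i$ for all $i<r$. An opening bracket at position $l$ has no partner iff $H_{l-1}<H_i$ for all $i\ge l$.

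Let $\alpha(w)$ be the string of closing brackets of $w$ that have no partner, and let $\beta(w)$ be the string of opening brackets that have none. We call $w$ \emph{consistent} if partners always have equal types. We call it \emph{well-balanced} if it is consistent and $\alpha(w)=\beta(w)=\varepsilon$; its nesting depth is then $\rg(w)$. For $x\in\Sigma^n$, we put $\dyck_{k,n,t}(x)=1$ iff $x$ is well-balanced and $\rg(x)\le k$.

The \emph{signature} $\sigma(w)$ and the \emph{level} $\lev(w)$ are defined as follows:
\begin{itemize}
\item if $w$ is consistent, then $\sigma(w)=(\alpha(w),\beta(w),\rg(w))$ and $\lev(w)=\rg(w)$;
\item otherwise, $\sigma(w)=\bot$ and $\lev(w)=\infty$.
\end{itemize}
For example, the string ``\texttt{)~[~(~)}'' has heights $0,-1,0,1,0$. It is consistent and has level $2$; its $\alpha$ is ``\texttt{)}'' and its $\beta$ is ``\texttt{[}''.

For an integer $j\ge0$, the \emph{truncated signature} is
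\[
\sigma_j(w)=\begin{cases}\sigma(w)&\text{if }\lev(w)\le j,\\ *&\text{otherwise.}\end{cases}
\]
Then $\dyck_{k,n,t}(x)=1$ iff $\sigma_k(x)$ has the form $(\varepsilon,\varepsilon,h)$. So it is enough to compute $\sigma_k$.

\subsection{Computational Model}\label{sec:model}

We work in the quantum query model over a finite alphabet $\Sigma$, where one query returns one symbol of the input $x\in\Sigma^n$. The least number of queries that suffices to compute $g(x)$ with error at most $1/3$ on every input is denoted by $Q(g)$. As in \cite{kk2021}, we count only queries.

We describe algorithms by families of finite-dimensional real vectors $u_{x,i}$ and $v_{x,i}$, indexed by inputs $x$ and positions $i$. For such a family, put
\[
\Delta(x,y)=\sum_{i:\,x_i\ne y_i}\langle u_{x,i},v_{y,i}\rangle,\quad
U(x)=\sum_i\|u_{x,i}\|^2,\quad V(x)=\sum_i\|v_{x,i}\|^2 .
\]
We use two kinds of families.
\begin{itemize}
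\item A \emph{procedure} comes with a function $\rho$ on $\Sigma^n$, called its \emph{record}. It satisfies $\Delta(x,y)=1$ if $\rho(x)\ne\rho(y)$, and $\Delta(x,y)=0$ otherwise. It \emph{determines} $g$ if $g(x)$ is a function of $\rho(x)$.
\item A \emph{test} for $F:X\to\{0,1\}$, where $X\subseteq\Sigma^n$, has vectors $u_{x,i}$ only for $F(x)=1$ and vectors $v_{y,i}$ only for $F(y)=0$. It satisfies $\Delta(x,y)=1$ for all such pairs. Thus $U$ is defined on the $1$-inputs and $V$ on the $0$-inputs.
\end{itemize}
A function has \emph{cost} at most $c$ if some procedure determines it with $U(x)\le c$ and $V(x)\le c$ for all $x$. The following result turns costs into query bounds.

\begin{lemma}[\cite{lmrss2011}, Theorems 1.1 and 3.4]\label{lm:adv}
If a procedure with record $\rho$ has $U(x),V(x)\le c$ for all $x$, then $Q(\rho)=O(c)$. The hidden constant is absolute; in particular, it does not depend on the input and output alphabets.
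\end{lemma}

Hence a function of cost at most $c$ has query complexity $O(c)$. The composition rules below are standard; compare \cite{r2009,lmrss2011,bt2020,by2023}. We include the proofs because we need the exact costs on each input.

\begin{lemma}\label{lm:rules}
The following constructions are available.
\begin{description}
\item[Query.] There is a procedure with record $x_i$ and $U=V=1$. There is also an empty procedure, with a constant record and $U=V=0$.
\item[Scaling.] For $\lambda>0$, the costs $(U,V)$ of a procedure or a test can be replaced by $(\lambda U,V/\lambda)$.
\item[Sequencing.] Let $P$ be a procedure with record $\rho$ and costs $U,V$. For each value $r$ of $\rho$, let $P_r$ be a procedure with record $\rho_r$ and costs $U_r,V_r$. Then there is a procedure with record $(\rho(x),\rho_{\rho(x)}(x))$ and costs
\[
U(x)+U_{\rho(x)}(x),\qquad V(x)+V_{\rho(x)}(x).
\]
If instead each $P_r$ is a test for the restriction of $F:\Sigma^n\to\{0,1\}$ to $\rho^{-1}(r)$, then there is a test for $F$ with these costs.
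\item[Disjunction.] If $F_1,\dots,F_m:\Sigma^n\to\{0,1\}$ have tests with costs $U_r\le1$ and $V_r$, then $F_1\vee\dots\vee F_m$ has a test with $U\le1$ and $V(y)=\sum_rV_r(y)$.
\item[Averaging.] Given $m$ tests for the same function, with costs $U_r,V_r$, there is a test for it with $U(x)=\frac1m\sum_rU_r(x)$ and $V(y)=\frac1m\sum_rV_r(y)$.
\item[Conversion.] For $c>0$, a function $F:\Sigma^n\to\{0,1\}$ has cost at most $c$ iff it has a test with $U\le1$ and $V\le c^2$.
\end{description}
\end{lemma}

\begin{proof}
For a query, take the scalars $u_{x,i}=v_{x,i}=1$ at position $i$ and zero elsewhere. For the empty procedure, take zero everywhere. For scaling, multiply each $u$ by $\sqrt\lambda$ and divide each $v$ by $\sqrt\lambda$.

In the next three rules, place the given families in mutually orthogonal spaces. For sequencing, give the input $x$ the sum of its vectors in $P$ and in $P_{\rho(x)}$. If $\rho(x)\ne\rho(y)$, then $P$ contributes $1$ to $\Delta(x,y)$, and the remaining components are orthogonal. If $\rho(x)=\rho(y)=r$, then $P$ contributes $0$, and $P_r$ contributes the required value.

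For a disjunction, give a $1$-input $x$ its vectors from the first test $r$ with $F_r(x)=1$. Give a $0$-input the sum of its vectors from all the tests. For averaging, give each input the sum of its vectors from all the tests, divided by $\sqrt m$. In both cases $\Delta(x,y)=1$, and the costs are as stated.

A procedure that determines $F$ contains a test for $F$, and scaling by $1/c$ gives one direction of the last rule. For the other direction, scale the test by $c$, so that $U,V\le c$. Then put
\begin{align*}
u'_{x,i}&=(u_{x,i},0), & v'_{x,i}&=(0,u_{x,i}) &&\text{if }F(x)=1,\\
u'_{y,i}&=(0,v_{y,i}), & v'_{y,i}&=(v_{y,i},0) &&\text{if }F(y)=0.
\end{align*}
These vectors form a procedure with record $F$ and both costs at most $c$.
\Endproof
\end{proof}

By repeated sequencing, a deterministic program that makes finitely many adaptive calls to procedures is itself a procedure. Its costs on $x$ are the sums of the costs of the calls made on $x$. A procedure for strings of length $m$ can be called on any window of length $m$, by taking zero vectors outside the window. We use both facts without further comment.

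\section{Quantum Algorithm}\label{sec:algo}

We first list the properties of signatures on which the algorithm relies.

\begin{lemma}\label{lm:props}
The level of a string is a function of its signature, and the following hold.
\begin{description}
\item[(P1)] $\sigma(ww')$ depends only on $\sigma(w)$ and $\sigma(w')$.
\item[(P2)] If $w'$ is a substring of $w$, then $\lev(w')\le\lev(w)$. Also, $\lev(w)=0$ iff $\sigma(w)=\sigma(\varepsilon)$.
\item[(P3)] If $a,b\in\Sigma$ and $\lev(aw)=\lev(w)=\lev(wb)<\infty$, then $\lev(awb)=\lev(w)$.
\item[(P4)] There is a map $G$ such that $\sigma(w)=G(\sigma(p),\sigma(s))$ whenever $p$ is a prefix of $w$, $s$ is a suffix of $w$, and $\lev(p)=\lev(s)=\lev(w)<\infty$.
\end{description}
\end{lemma}

\begin{proof}
The first claim is immediate from the definition.

(P1) If $w$ or $w'$ is inconsistent, then so is $ww'$. Suppose that both are consistent. The new pairs of partners in $ww'$ join the $i$-th last symbol of $\beta(w)$ to the $i$-th symbol of $\alpha(w')$, for $i\le\min(|\beta(w)|,|\alpha(w')|)$. So the two signatures tell us whether $ww'$ is consistent, and they give $\alpha(ww')$ and $\beta(ww')$. The least, greatest and final heights of a string are $-|\alpha|$, $\rg-|\alpha|$ and $|\beta|-|\alpha|$. These numbers for $w$ and $w'$ give $\rg(ww')$.

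(P2) Passing to a substring preserves consistency and does not increase the range. Only the empty string has level $0$.

(P3) Let $H_0,\dots,H_m$ be the heights of $awb$. Since $aw$, $w$ and $wb$ have equal ranges, both $H_0$ and $H_m$ lie between the minimum and the maximum of $H_1,\dots,H_{m-1}$. Hence $\rg(awb)=\rg(w)$. For the same reason, positions $1$ and $m$ are not partners. Every pair of partners thus lies in $aw$ or in $wb$, and so $awb$ is consistent.

(P4) Since $\rg(p)=\rg(w)$, the least height of $w$ is attained within $p$. Every closing bracket after $p$ therefore has a partner, and $\alpha(w)=\alpha(p)$. Symmetrically, $\beta(w)=\beta(s)$. So $\sigma(w)=(\alpha(p),\beta(s),\rg(p))$.
\Endproof
\end{proof}

We construct procedures for $\sigma_0,\sigma_1,\dots,\sigma_k$ in turn. Until Section~\ref{sec:compl}, fix $j\ge0$ and $A\ge1$, and assume that
\begin{equation}\label{eq:hyp}
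\text{for every power of two $m$, $\sigma_j$ on $\Sigma^m$ has cost at most $A\sqrt m$.}
\end{equation}
Call a string \emph{clean} if its level is at most $j$. By (P2), the empty string is clean, and substrings of clean strings are clean. If $w$ is not clean, let $\pre(w)$ and $\suf(w)$ be its shortest prefix and its shortest suffix that are not clean. If $w$ is clean, let $\pre(w)=\suf(w)=w$.

Let $n$ be a power of two. The procedure for $\sigma_{j+1}(x)$, where $x\in\Sigma^n$, has three steps.

\textbf{Step 1.} Determine $\sigma(\pre(x))$ and $\sigma(\suf(x))$ by binary search (Section~\ref{sec:step1}).

\textbf{Step 2.} Determine whether $\lev(x)>j+1$ (Section~\ref{sec:step2}). This is the step at which earlier algorithms lose a logarithmic factor.

\textbf{Step 3.} If $\lev(x)>j+1$, return $*$. Otherwise, return $\sigma(\pre(x))$ if $\pre(x)$ is clean, and $G(\sigma(\pre(x)),\sigma(\suf(x)))$ if it is not.

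\subsection{The Procedure for Step 1}\label{sec:step1}

We describe this step for an arbitrary window, because Step 2 uses it too.

\begin{lemma}\label{lm:prefix}
Let $m=2^h$, and let $W$ be a window with $|W|\le m$. Each of the functions $\sigma(\pre(x[W]))$ and $\sigma(\suf(x[W]))$ has cost at most $2.5A\sqrt m$.
\end{lemma}

\begin{algorithm}[ht]
\caption{Computing $\sigma(\pre(w))$ for $1\le|w|\le2^h$.}\label{alg:prefix}
\begin{algorithmic}
\State $q\gets0$ \Comment{$\sigma(w[1,q])$ is known at all times}
\For{$i=h-1,\dots,0$}
  \If{$q+2^i<|w|$ \textbf{and} $\sigma_j(w[q+1,q+2^i])\ne *$}
    \State obtain $\sigma(w[1,q+2^i])$ by (P1)
    \If{$\lev(w[1,q+2^i])\le j$}
      \State $q\gets q+2^i$
    \EndIf
  \EndIf
\EndFor
\State query $w_{q+1}$ and obtain $\sigma(w[1,q+1])$ by (P1)
\State \Return $\sigma(w[1,q+1])$
\end{algorithmic}
\end{algorithm}

\begin{proof}
Put $w=x[W]$. We may assume that $w$ is nonempty. Let $q^*$ be the largest $q<|w|$ for which $w[1,q]$ is clean. Then $\pre(w)=w[1,q^*+1]$.

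By (P2), iteration $i$ of Algorithm~\ref{alg:prefix} increases $q$ exactly when $q+2^i\le q^*$. Since $q^*<2^h$, the loop ends with $q=q^*$. Iteration $i$ makes at most one call, on a window of length $2^i$. By \eqref{eq:hyp}, the total cost is at most
\[
1+A\sum_{i=0}^{h-1}2^{i/2}=1+(1+\sqrt2)A(\sqrt m-1)\le2.5A\sqrt m .
\]
The procedure for $\suf$ is the mirror image of this one.
\Endproof
\end{proof}

\subsection{The Procedure for Step 2}\label{sec:step2}

\subsubsection{Reduction to a search among leaves.}
A \emph{block} is a window of the form $[(i-1)2^h+1,\,i2^h]$ contained in $[1,n]$. The blocks form a binary tree in which the children of a block are its two halves. The following notions depend on the input $x$.
\begin{itemize}
\item A block $B$ is \emph{terminal} if $|B|=1$ or $x[B]$ is clean. Every block inside a terminal block is terminal.
\item The \emph{leaves} of a block $B$ are the maximal terminal blocks among those contained in $B$. They form a partition of $B$.
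\item Let $L$ and $R$ be the windows of $4|B|$ positions immediately to the left and to the right of $B$, intersected with $[1,n]$. The \emph{extension} of $B$ is the following substring of $x$:
\[
\ext(B)=\suf(x[L])\;x[B]\;\pre(x[R]).
\]
\item A block $B$ is \emph{marked} if it is terminal and $\lev(\ext(B))>j+1$.
\end{itemize}

\begin{lemma}\label{lm:mark}
For every block $B$, deciding whether $B$ is terminal has cost at most $A\sqrt{|B|}$, and deciding whether $B$ is marked has cost at most $11A\sqrt{|B|}$.
\end{lemma}

\begin{proof}
If $|B|=1$, query its symbol. Otherwise, determine $\sigma_j(x[B])$. At cost at most $A\sqrt{|B|}$, we learn whether $B$ is terminal and, if it is, we learn $\sigma(x[B])$. By Lemma~\ref{lm:prefix}, the signatures of $\suf(x[L])$ and $\pre(x[R])$ cost at most $2.5A\sqrt{4|B|}=5A\sqrt{|B|}$ each. Property (P1) then gives $\sigma(\ext(B))$.
\Endproof
\end{proof}

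\begin{lemma}\label{lm:witness}
We have $\lev(x)>j+1$ iff some leaf of $[1,n]$ is marked.
\end{lemma}

\begin{proof}
If some block is marked, then $\lev(x)>j+1$ by (P2).

Conversely, let $x[l,r]$ be a shortest substring of level greater than $j+1$. We claim that its interior $x[l+1,r-1]$ is clean. This is clear if the interior is empty. Otherwise, $x[l,r-1]$ and $x[l+1,r]$ have level at most $j+1$ by minimality. If the interior were not clean, then it and these two strings would all have level exactly $j+1$. By (P3), so would $x[l,r]$, a contradiction.

Let $B=[l',r']$ be a longest leaf of $[1,n]$ that intersects $[l,r]$, and put $d=|B|$. The window $[l+1,r-1]$ contains no block of length $2d$: such a block would be terminal, and would lie in a longer leaf that intersects $[l,r]$. Any $4d-1$ consecutive positions of $[1,n]$ contain a block of length $2d$. Hence $r-l+1\le4d$.

Suppose that $l<l'$. Since $l'\le r$, the window $[l,l'-1]$ is contained in $L$, and $x[l+1,l'-1]$ is a substring of the interior. So every suffix of $x[L]$ shorter than $l'-l$ is clean, and $\suf(x[L])$ covers $[l,l'-1]$. Symmetrically, if $r>r'$, then $\pre(x[R])$ covers $[r'+1,r]$. Thus $\ext(B)$ contains $x[l,r]$, and $B$ is marked by (P2).
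\Endproof
\end{proof}

\subsubsection{Searching the leaves.}
For a block $B$, let $F_B(x)=1$ iff some leaf of $B$ is marked. If $B$ is terminal, then $F_B$ says whether $B$ itself is marked. Otherwise $F_B=F_{B'}\vee F_{B''}$, where $B'$ and $B''$ are the halves of $B$.

Checking directly whether $B$ is terminal costs $A\sqrt{|B|}$, which is too much to pay at every node of the tree. However, any non-terminal block inside $B$ already shows that $B$ is not terminal. Algorithm~\ref{alg:search} looks for one by growing a block around a random position. This is cheap unless the position lies in a leaf of length comparable to $|B|$, and each leaf is comparable to only a few of its ancestors. In the listing, the random choice stands for the averaging rule of Lemma~\ref{lm:rules}, and $\vee$ stands for the disjunction rule.

\begin{algorithm}[ht]
\caption{$\textsc{Search}(B)$, a test for $F_B$.}\label{alg:search}
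\begin{algorithmic}
\State choose $z\in B$ uniformly at random
\State $C\gets\{z\}$
\While{$C\ne B$ \textbf{and} the parent of $C$ is terminal}
  \State $C\gets$ the parent of $C$
\EndWhile
\If{$C=B$}
  \State \Return whether $B$ is marked
\Else
  \State \Return $\textsc{Search}(B')\vee\textsc{Search}(B'')$
\EndIf
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lm:leaf}
The function $F_{[1,n]}$ has cost at most $36A\sqrt n$.
\end{lemma}

\begin{proof}
For an input $x$ and a position $z\in B$, let $d_{B,z}(x)$ be the length of the leaf of $B$ that contains $z$. Define
\[
\theta_{B,z}(x)=\sqrt{\frac{d_{B,z}(x)}{|B|}},\qquad
\Phi_B(x)=\frac1{|B|}\sum_{z\in B}\theta_{B,z}(x).
\]
Both numbers lie in $(0,1]$, and both equal $1$ if $B$ is terminal. If $B$ is not terminal, its leaves are the leaves of its two halves. Passing from $B$ to the half that contains $z$ then multiplies $\theta$ by $\sqrt2$, and so
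\begin{equation}\label{eq:potential}
\tfrac12\bigl(\Phi_{B'}(x)+\Phi_{B''}(x)\bigr)=\sqrt2\,\Phi_B(x).
\end{equation}
We prove by induction on $|B|$ that $F_B$ has a test with costs
\begin{equation}\label{eq:invariant}
U_B(x)\le1,\qquad V_B(y)\le A^2|B|\bigl(1296-960\,\Phi_B(y)\bigr).
\end{equation}
Since $1296=36^2$, the lemma then follows by the conversion rule.

\emph{The loop.} Fix $z\in B$, and write $d=d_{B,z}$ and $\theta=\theta_{B,z}$. The loop of Algorithm~\ref{alg:search} ends with $C$ equal to the leaf of $B$ that contains $z$. It is thus a procedure whose record determines $d$ and $\theta$. It examines blocks whose lengths are distinct powers of two not exceeding $2d$. By Lemma~\ref{lm:mark}, both of its costs on any given input are at most
\[
\frac{A\sqrt{2d}}{1-2^{-1/2}}=(2+2\sqrt2)A\sqrt d\le5A\sqrt{|B|}\,\theta .
\]
Scale this procedure by $1/(35A\sqrt{|B|})$, a number that does not depend on the input. Its costs become
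\begin{equation}\label{eq:loop}
U(x)\le\theta(x)/7,\qquad V(y)\le175A^2|B|\,\theta(y).
\end{equation}

\emph{The continuation.} For each value of the record, we choose a test for $F_B$ on the inputs with that record.
\begin{itemize}
\item If $\theta=1$, then $B$ is terminal. By Lemma~\ref{lm:mark} and conversion, there is a test for whether $B$ is marked with $U\le1$ and $V\le121A^2|B|$. This is the only case when $|B|=1$.
\item If $\theta<1$, then $B$ is not terminal. We take the disjunction of the tests for $F_{B'}$ and $F_{B''}$ given by the induction hypothesis. It has $U\le1$ and $V=V_{B'}+V_{B''}$.
\end{itemize}
Scale the chosen test by $1-\theta/7$, which is a constant for each value of the record. This multiplies its cost $V$ by $(1-\theta/7)^{-1}\le1+\theta/6$. Sequencing it after the loop gives a test for $F_B$ with $U\le\theta/7+(1-\theta/7)=1$.

Now average these tests over $z\in B$. The result is a test for $F_B$ with $U_B\le1$. It remains to bound $V_B(y)$ for a $0$-input $y$.

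\emph{The terminal case.} If $B$ is terminal for $y$, then $\Phi_B(y)=1$, and
\[
V_B(y)\le A^2|B|\bigl(175+\tfrac76\cdot121\bigr)<336A^2|B|=A^2|B|(1296-960).
\]

\emph{The non-terminal case.} Otherwise, put $\Phi=\Phi_B(y)$ and $Z=V_{B'}(y)+V_{B''}(y)$. Note that $Z$ does not depend on $z$. The induction hypothesis and \eqref{eq:potential} give
\[
Z\le A^2|B|\bigl(1296-960\sqrt2\,\Phi\bigr),
\]
and in particular $Z/6\le216A^2|B|$. The average of $\theta_{B,z}(y)$ over $z$ is $\Phi$. By \eqref{eq:loop},
\begin{align*}
V_B(y)&\le175A^2|B|\,\Phi+Z+\Phi Z/6\\
&\le A^2|B|\bigl(1296-(960\sqrt2-175-216)\,\Phi\bigr).
\end{align*}
Since $960\sqrt2>1357$, the number $960\sqrt2-175-216$ exceeds $960$. This proves \eqref{eq:invariant}.
\Endproof
\end{proof}

\subsection{Query Complexity}\label{sec:compl}

We now combine the steps. Since Lemma~\ref{lm:props}, we have used no other property of brackets, so we state the result in general form.

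\begin{theorem}\label{th:general}
Let $\Sigma$ be a finite alphabet and let $\sigma$ be a map defined on $\Sigma^*$. Let $\lev(w)\in\{0,1,2,\dots\}\cup\{\infty\}$ be a function of $\sigma(w)$, and suppose that \textnormal{(P1)--(P4)} hold. Then, for all $j\ge0$ and $n\ge1$, the function $\sigma_j$ on $\Sigma^n$ has quantum query complexity $O(41^j\sqrt n)$. The hidden constant is absolute.
\end{theorem}

\begin{proof}
We first prove \eqref{eq:hyp} with $A=41^j$ by induction on $j$.

By (P1) and (P2), a string has level $0$ iff each of its symbols has level $0$, and its signature is then $\sigma(\varepsilon)$. So $\sigma_0$ on $\Sigma^m$ is determined by a disjunction of $m$ predicates of cost at most $1$. By the conversion and disjunction rules, it has cost at most $\sqrt m$.

Assume \eqref{eq:hyp} for $j$, and let $n$ be a power of two. Step 1 costs at most $5A\sqrt n$ by Lemma~\ref{lm:prefix}. Step 2 costs at most $36A\sqrt n$ by Lemmas~\ref{lm:witness} and~\ref{lm:leaf}. Step 3 makes no calls. The total is $41A\sqrt n$.

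The value returned in Step 3 is $\sigma_{j+1}(x)$. This is clear if $\lev(x)>j+1$. If $\pre(x)$ is clean, then $\pre(x)=x$. In the remaining case, $x$, $\pre(x)$ and $\suf(x)$ all have level exactly $j+1$, and (P4) applies. This completes the induction.

For arbitrary $n$, cut $x$ into pieces whose lengths are distinct powers of two, and determine $\sigma_j$ of each piece. If some answer is $*$, then $\sigma_j(x)=*$ by (P2). Otherwise (P1) gives $\sigma(x)$, and hence $\sigma_j(x)$. The total cost is at most $(2+\sqrt2)\,41^j\sqrt n$. One application of Lemma~\ref{lm:adv} finishes the proof.
\Endproof
\end{proof}

\begin{theorem}\label{th:upper}
For all $k,n,t\ge1$, there is a quantum algorithm that solves $\dyck_{k,n,t}$ with $O(41^k\sqrt n)$ queries and error probability at most $1/3$. The hidden constant does not depend on $k$, $n$ or $t$.
\end{theorem}

\begin{proof}
The value $\dyck_{k,n,t}(x)$ is a function of $\sigma_k(x)$. Apply Lemma~\ref{lm:props} and Theorem~\ref{th:general}.
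\Endproof
\end{proof}

The lower bound in the next statement is due to Ambainis et al.\ \cite{abi2020}. Its extension to $t>1$ was observed in \cite{kk2021}.

\begin{corollary}\label{cor:tight}
There are absolute constants $c>1$ and $c_1,c_2>0$ such that, for all even $n\ge2$, all $1\le k\le\log_2n$ and all $t\ge1$,
\[
c_1\,c^k\sqrt n\;\le\;Q(\dyck_{k,n,t})\;\le\;c_2\,41^k\sqrt n .
\]
\end{corollary}

\begin{proof}
The lower bound for $t=1$ is proved in \cite{abi2020}; see also \cite[Theorem~57]{ls2026}. For larger $t$, restrict the input to one type of brackets. The upper bound is Theorem~\ref{th:upper}.
\Endproof
\end{proof}

In this range of parameters, the corollary tells us exactly which depths admit a quadratic speed-up. The complexity is $O(\sqrt n)$ iff $k=O(1)$. It is $\sqrt n(\log n)^{O(1)}$ iff $k=O(\log\log n)$. It is $n^{1/2+o(1)}$ iff $k=o(\log n)$.

\section{Generalizing the Algorithm}\label{sec:general}

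\subsection{Arbitrary Encodings of Brackets}

Let the input alphabet be $\{1,\dots,2T\}$ with $T>t$. Theorem~\ref{th:upper} solves $\dyck_{k,n,T}$ at a cost that does not depend on $T$. If codes above $2t$ are to be rejected, one additional Grover search suffices.

Khadiev and Kravchenko \cite{kk2021} also consider the problem $\dyck'_{k,n,t}$, in which any $t$ types may be used. That is, $\dyck'_{k,n,t}(x)=1$ iff $\dyck_{k,n,T}(x)=1$ and at most $t$ distinct types occur in $x$. They count the types with $O(t\sqrt n\log t)$ queries. The better bound $O(\sqrt{nt})$ for this subproblem follows from D\"urr et al.\ \cite{dhhm2006}; see also \cite{ls2026}. We include short proofs of the bounds we need.

\begin{theorem}\label{th:prime}
We have $Q(\dyck'_{k,n,t})=O\bigl((41^k+\sqrt t)\sqrt n\bigr)$. If $n$ is even, $1\le k\le\log_2n$ and $1\le t\le n/4$, then also $Q(\dyck'_{k,n,t})=\Omega\bigl((c^k+\sqrt t)\sqrt n\bigr)$, with $c$ as in Corollary~\ref{cor:tight}.
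\end{theorem}

\begin{proof}
To count the types, move from left to right and keep the set of types seen so far. By Lemma~\ref{lm:rules}, deciding whether a window of length $m$ contains a type outside this set has cost at most $\sqrt m$. Doubling the window and then using binary search, we reach the next new type, or the end of the input, at cost $O(\sqrt g)$, where $g$ is the number of positions advanced. We stop after at most $t+1$ rounds, and the values of $g$ sum to at most $n$. By the Cauchy--Schwarz inequality, the total cost is $O(\sqrt{nt})$. Lemma~\ref{lm:adv} and Theorem~\ref{th:upper} give the upper bound.

Restricting the input to one type gives $\Omega(c^k\sqrt n)$. For the other term, consider concatenations of $n/2$ well-balanced strings of length two, which we call pairs. In a negative input, each of the types $2,\dots,t+1$ occupies exactly one pair, and all the other pairs have type $1$. Relate it to the $t$ positive inputs obtained by changing one of those $t$ pairs to type $1$. Each such positive input is related to $n/2-t+1$ negative inputs. For any input and any position, at most one related input differs from it at that position. The adversary theorem of Ambainis \cite{a2002} gives $\Omega(\sqrt{t(n/2-t+1)})=\Omega(\sqrt{nt})$.
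\Endproof
\end{proof}

\subsection{Star-Free Languages}

A finite monoid $M$ is \emph{aperiodic} if there is an $e\ge1$ such that $m^e=m^{e+1}$ for all $m\in M$. By Sch\"utzenberger's theorem \cite{s1965}, a language is star-free iff it has the form $\sigma^{-1}(X)$ for a morphism $\sigma:\Sigma^*\to M$ into a finite aperiodic monoid and a set $X\subseteq M$.

The \emph{depth} of $m\in M$ is the largest $j$ for which there is a chain of principal ideals
\[
M\supsetneq Mm_1M\supsetneq\dots\supsetneq Mm_jM=MmM .
\]
It is $0$ if $MmM=M$. Let $D(M)$ be the largest depth of an element, so that $D(M)<|M|$. For a morphism $\sigma:\Sigma^*\to M$, we now define $\lev(w)$ as the depth of $\sigma(w)$. Induction along ideals goes back to \cite{s1965} and is also the basis of the algorithm in \cite{ags2019}. The next lemma restates classical facts about these ideals in our terms.

\begin{lemma}\label{lm:monoid}
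If $M$ is finite and aperiodic, then $\sigma$ and $\lev$ satisfy \textnormal{(P1)--(P4)}.
\end{lemma}

\begin{proof}
If $m=gmh$ in $M$, then $m=g^emh^e$. Aperiodicity therefore gives
\begin{equation}\label{eq:cancel}
m=gmh\quad\Longrightarrow\quad m=gm=mh .
\end{equation}

Property (P1) holds because $\sigma$ is a morphism.

(P2) If $w'$ is a substring of $w$, then $M\sigma(w)M\subseteq M\sigma(w')M$. So $\lev(w')\le\lev(w)$, with equality iff the two ideals coincide. The identity has depth $0$. Conversely, if $m$ has depth $0$, then $1=g\cdot1\cdot(mh)$ for some $g,h$. By \eqref{eq:cancel}, $1=mh=m\cdot1\cdot h$, and a second application gives $m=1$.

Next, let $p$ be a prefix of $w=pw'$ with $\lev(p)=\lev(w)$. The ideals coincide, so $\sigma(p)=g\,\sigma(p)\,\sigma(w')h$ for some $g,h$. By \eqref{eq:cancel}, $\sigma(p)=\sigma(w)h$. The same argument applies to a suffix $s$ with $\lev(s)=\lev(w)$. For such $p$ and $s$ we thus have, respectively,
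\begin{equation}\label{eq:green}
\sigma(p)M=\sigma(w)M,\qquad M\sigma(s)=M\sigma(w).
\end{equation}

(P3) By \eqref{eq:green}, $\sigma(w)=g\,\sigma(aw)$ and $\sigma(w)=\sigma(wb)h$ for some $g,h$. Then $g\,\sigma(awb)h=\sigma(wb)h=\sigma(w)$. So $\sigma(awb)$ and $\sigma(w)$ generate the same ideal.

(P4) Suppose that two triples $(w,p,s)$ and $(w',p',s')$ satisfy the hypothesis, with $\sigma(p)=\sigma(p')$ and $\sigma(s)=\sigma(s')$. Put $m=\sigma(w)$ and $m'=\sigma(w')$. By \eqref{eq:green}, $mM=m'M$ and $Mm=Mm'$. So $m'=mh$ and $m=gm'=gmh$ for some $g,h$. By \eqref{eq:cancel}, $m=mh=m'$. Hence the map $G$ is well defined.
\Endproof
\end{proof}

\begin{theorem}\label{th:starfree}
The product of $n$ elements of a finite aperiodic monoid $M$ can be computed with $O(41^{D(M)}\sqrt n)$ quantum queries, where the hidden constant is absolute. Every fixed star-free language has quantum query complexity $O(\sqrt n)$.
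\end{theorem}

\begin{proof}
For every morphism $\sigma:\Sigma^*\to M$ we have $\sigma_{D(M)}=\sigma$. By Lemma~\ref{lm:monoid} and Theorem~\ref{th:general}, $\sigma$ can be computed with $O(41^{D(M)}\sqrt n)$ queries. Taking $\Sigma=M$ gives the first claim, and Sch\"utzenberger's theorem gives the second.
\Endproof
\end{proof}

For example, $\Sigma^*20^*2\Sigma^*$ can be recognized with $O(\sqrt n)$ queries. In a nontrivial aperiodic monoid, a product equals $1$ only if every factor does, so computing it is at least as hard as unstructured search \cite{ls2026}. The complexity for every fixed monoid of this kind is therefore $\Theta(\sqrt n)$. When $M$ grows with $n$ and $D(M)$ is large, the bounds of \cite{ls2026} can be better than ours.

We have not optimized the constant $41$, and the best base of the exponential for $\dyck_{k,n,t}$ remains open. Our results bound only the number of queries. It would also be interesting to implement the algorithm with a comparable number of gates.

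\begin{thebibliography}{99}

\bibitem{ags2019}
S.~Aaronson, D.~Grier, and L.~Schaeffer.
A quantum query complexity trichotomy for regular languages.
In \emph{FOCS 2019}, pages 942--965. arXiv:1812.04219.

\bibitem{a2002}
A.~Ambainis.
Quantum lower bounds by quantum arguments.
\emph{Journal of Computer and System Sciences}, 64(4):750--767, 2002.

\bibitem{abi2020}
A.~Ambainis, K.~Balodis, J.~Iraids, K.~Khadiev, V.~K\c{l}evickis, K.~Pr\={u}sis, Y.~Shen, J.~Smotrovs, and J.~Vihrovs.
Quantum lower and upper bounds for 2D-grid and Dyck language.
In \emph{MFCS 2020}, LIPIcs 170. arXiv:2007.03402.

\bibitem{akv2023}
A.~Ambainis, M.~Kokainis, and J.~Vihrovs.
Improved algorithm and lower bound for variable time quantum search.
In \emph{TQC 2023}.

\bibitem{bt2020}
S.~Beigi and L.~Taghavi.
Quantum speedup based on classical decision trees.
\emph{Quantum}, 4:241, 2020.

\bibitem{by2023}
A.~Belovs and D.~Yolcu.
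One-way ticket to Las Vegas and the quantum adversary.
arXiv:2301.02003, 2023.

\bibitem{bps2019}
H.~Buhrman, S.~Patro, and F.~Speelman.
The quantum strong exponential-time hypothesis.
arXiv:1911.05686, 2019.

\bibitem{ckksw2022}
A.~M. Childs, R.~Kothari, M.~Kovacs-Deak, A.~Sundaram, and D.~Wang.
Quantum divide and conquer.
arXiv:2210.06419, 2022.

\bibitem{c2025}
A.~Cornelissen.
Quantum algorithms through graph composition.
arXiv:2504.02115, 2025.

\bibitem{dhhm2006}
C.~D\"urr, M.~Heiligman, P.~H{\o}yer, and M.~Mhalla.
Quantum query complexity of some graph problems.
\emph{SIAM Journal on Computing}, 35(6):1310--1328, 2006.

\bibitem{g96}
L.~K. Grover.
A fast quantum mechanical algorithm for database search.
In \emph{STOC 1996}, pages 212--219.

\bibitem{k2022}
K.~Khadiev.
Lecture notes on quantum algorithms.
arXiv:2212.14205, 2022.

\bibitem{kk2021}
K.~Khadiev and D.~Kravchenko.
Quantum algorithm for Dyck language with multiple types of brackets.
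arXiv:2106.09374, 2021.

\bibitem{lmrss2011}
T.~Lee, R.~Mittal, B.~W. Reichardt, R.~\v{S}palek, and M.~Szegedy.
Quantum query complexity of state conversion.
In \emph{FOCS 2011}, pages 344--353. arXiv:1011.3020.

\bibitem{ls2026}
T.~Lee and M.~Santha.
The quantum query complexity of the semigroup product problem.
arXiv:2609.39974, 2026.

\bibitem{r2009}
B.~W. Reichardt.
Span programs and quantum query complexity: The general adversary bound is nearly tight for every Boolean function.
In \emph{FOCS 2009}, pages 544--551.

\bibitem{s1965}
M.~P. Sch\"utzenberger.
On finite monoids having only trivial subgroups.
\emph{Information and Control}, 8(2):190--194, 1965.

\end{thebibliography}

\end{document}
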